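# Correlation Length of Lattice Yang-Mills Theory at Weak Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the plaquette correlation length of four-dimensional Wilson lattice gauge theory is at least $e^{c\beta}$ at large inverse coupling $\beta$, and that the mass gap of the three-dimensional theory is at most $C/\beta$. Both bounds hold in infinite volume, for every compact connected simple gauge group. To obtain them we cut the lattice into blocks, fix an axial gauge in each block, and renormalize the Schwinger-Dyson equations. Reflection positivity replaces the large field expansion.

## 1. Introduction

The subject of this paper is Wilson's lattice gauge theory [18] on $\mathbb Z^d$, $d=3$ or $4$, with the action
$$S(U)=\tfrac12\sum_p|U_p-1|^2=\sum_p\operatorname{Re}\operatorname{tr}(1-U_p).\tag{1}$$
Here the bond variables $U_e$ lie in a closed connected group $G\subset U(n)$ with simple Lie algebra $\mathfrak g$, for instance $SU(n)$. We write $U_p$ for the holonomy around a plaquette and $|\cdot|$ for the Hilbert-Schmidt norm. A *periodic state* is an infinite-volume weak limit point of the measures $Z^{-1}e^{-\beta S}\prod dU_e$ on cubic tori of even side.

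Our aim is to bound the correlation length from below as $\beta\to\infty$. Asymptotic freedom [14] predicts that it is exponentially large in $\beta$ for $d=4$, and scaling predicts the order $\beta$ for $d=3$. Its divergence for $d=4$ is the second half of the lattice mass gap problem as posed by Chatterjee [7, Problem 5.1].

The classical rigorous results concern strong coupling [16] and abelian models [10, 13]. The closest earlier work is Balaban's proof of ultraviolet stability on tori [3, 4], which controls effective actions and partition functions. To reach infinite-volume correlations we have to overcome two difficulties.

**Absence of a gluon mass.** A mass term is a relevant perturbation, so an error that is a power of $1/\beta$ ends all control after $O(\log\beta)$ scales. We need accuracy $e^{-c\beta}$. We obtain it by approximating, in $L^1$, the logarithmic derivative of the law of each block field by an exactly gauge covariant function. Covariance and lattice symmetry leave no room for a mass term in that function.

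**Large fields.** Local equations cannot exclude a large, nearly constant curvature. Reflection positivity can, because a suitable component of the curvature is odd under reflection. The work lies in finding a parallel transport across the mirror that is both reflection positive and close to the block field.

### 1.1 Main results

Let $W=|U_p-1|^2=2n-2\operatorname{Re}\operatorname{tr}U_p$ for the plaquette at the origin in the $(2,3)$-plane, and let $W_t$ be its translate by $t\mathbf e_1$. Reflection positivity gives
$$\operatorname{Cov}(W,W_t)=\int_0^1\lambda^t\,d\nu(\lambda)\tag{2}$$
for a positive measure $\nu$. The *plaquette correlation length* $\xi\in[0,\infty]$ is defined by $1/\xi=-\lim_t t^{-1}\log\operatorname{Cov}(W,W_t)$.

**Theorem A.** *Let $d=4$. There is $c>0$ such that, for all sufficiently large $\beta$, every periodic state satisfies $\xi\ge e^{c\beta}$.*

The *mass gap* $m$ is the largest number such that
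$$|\operatorname{Cov}(f,g)|\le e^{-mt}(\operatorname{Var}f\,\operatorname{Var}g)^{1/2}$$
for all $t\ge1$ and all bounded local gauge invariant $f,g$ supported in $\{x_1\le0\}$ and $\{x_1\ge t\}$. It is the spectral gap of the Osterwalder-Schrader Hamiltonian. Since $m\le1/\xi$, Theorem A gives $m\le e^{-c\beta}$ for $d=4$.

**Theorem B.** *Let $d=3$. There is $C$ such that, for all sufficiently large $\beta$, every periodic state satisfies $m\le C/\beta$.*

**Remark 1.1.** We do not prove that $m>0$, nor do we identify the predicted value of $c$. A construction of a continuum limit for the four-dimensional Wilson action is reported in [19]. We have not been able to consult that construction and cannot compare its estimates with ours. For the two-dimensional $O(4)$ model, sharp mass bounds are given in [17].

### 1.2 Plan of the paper

Section 2 collects background. Section 3 defines the block fields and states the renormalization step, which is proved in Section 4. Section 5 treats large fields, and Section 6 proves the theorems. The Gaussian estimates are in Appendix A.

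Several tools are borrowed. The group-valued average is a variant of Balaban's [2], and adding noise to it follows Bell and Wilson [6]. The Gaussian estimates are of the type developed in [1, 12]. Langevin dynamics is used for locality as in [11, 15], and measures are compared by the generator form of Stein's method [5].

### 1.3 Notations

Bonds and plaquettes are located at their base points, and distances are in $\ell^1$. No constant depends on $\beta$, on the level $k$, or on the state.

| Notation | Meaning |
|---|---|
| $\mathrm d$, $\partial_\mu$ | lattice exterior derivative, forward difference |
| $\nabla_e$ | $\mathfrak g$-valued derivative along $U_e\mapsto e^{tX}U_e$ |
| $F(p)$ | $\lvert U_p-1\rvert$ |
| $\omega(x)$ | $\exp(-\sqrt{\lvert x\rvert})$ |
| $C,c$ | constants depending only on $G\subset U(n)$ |
| $C_M,c_M$ | constants depending also on the block size $M$ |
| $C_*,c_*$ | constants depending also on the other parameters fixed so far |

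## 2. Background

### 2.1 Periodic states

Fix a periodic state. It is a Gibbs state, invariant under gauge transformations and lattice symmetries. It is reflection positive for coordinate planes through sites and between sites [16].

We need a covariant form of the last property. Let $e$ cross a plane between sites into its positive side. Let $f$ be a bounded local $\mathfrak g$-valued function of the bonds on that side, transforming by $\operatorname{Ad}$ at the end point of $e$, and let $\Theta f$ be its mirror image. Then
$$\mathbb E\langle\Theta f,\operatorname{Ad}(U_e)f\rangle\ge0.\tag{3}$$
Indeed, on the torus the crossing bonds can be gauged to $1$. Each crossing plaquette then contributes the positive definite kernel $\exp(\beta\operatorname{Re}\operatorname{tr}UU'^*)$.

On a torus of volume $v$, the chessboard estimate [9] bounds the probability of an event in a unit cube by the $v$-th root of the probability that all its reflected copies occur. For the event $F(p)>t$ the copies force $S\ge2^{1-d}t^2v$, while $Z\ge(C\beta)^{-Cv}$. Hence
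$$\mathbb P(F(p)>t)\le C\beta^Ce^{-c\beta t^2}.\tag{4}$$

### 2.2 Axial gauge and quasi-local functions

The *comb* at $x$ is the tree of paths from $x$ that adjust the coordinates $1,\dots,d$ in this order. Let $U^x$ be the configuration equal to $1$ on the comb that is obtained from $U$ by a gauge transformation trivial at $x$. Each bond closes the comb to the boundary of a strip of plaquettes, so
$$|U^x_e-1|\le\sum_{|p-x|\le|e-x|}F(p).\tag{5}$$
The same bound holds for a 1-form $A$ in this *axial gauge*, with $|\mathrm dA|$ in place of $F$.

Fix a smooth conjugation equivariant map $\ell:G\to\mathfrak g$ with $\ell(g^{-1})=-\ell(g)$ and $\ell=\log$ near $1$. Put $A^x(U)=(\ell(U^x_e))_e$.

All functions that we differentiate are continuous in the product topology, together with their derivatives. For a function $f$ located at $x$, we say that its $j$-th derivatives are *bounded by $a$ at rate $\gamma$* if
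$$|\nabla_{e_1}\cdots\nabla_{e_j}f|\le a\min_i\omega(e_i-x)^\gamma .$$
The least $a$ valid for all configurations is $\|f\|_{j,\gamma}$, and $\|f\|_{0,\gamma}=\sup|f|$.

Two facts will be used often. First, $\sum_y\omega(x-y)^{\gamma'}\omega(y)^\gamma\le C\omega(x)^\gamma$ when $\gamma'>\gamma$. Second, a family of kernels that is bounded at rate $9$ and tends to zero entrywise tends to zero at rate $8$.

### 2.3 Forces

A *force* is a translation covariant family $J=(J_e)$ of $\mathfrak g$-valued functions, where $J_e$ transforms by $\operatorname{Ad}$ at the base point $x$ of $e$. Thus $J_e(U)=J_e(U^x)$, and the norms of the derivatives of $J_e$ are gauge invariant.

Since $\mathfrak g$ is simple, $J(1)=0$ and the linearization $J^{\rm lin}$ at $U=1$ acts as a scalar on $\mathfrak g$. It is a convolution operator on 1-forms, with $J^{\rm lin}\mathrm d=0$. Conversely, an exponentially decaying convolution operator $L$ with $L\mathrm d=0$ is the linearization of the force $\mathbf L_e(U)=(LA^x(U))_e$.

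A convolution operator is *irrelevant* if its symbol is $O(|\kappa|^3)$ at momentum $\kappa=0$. It then annihilates 1-forms with polynomial components of degree at most two.

**Lemma 2.1.** *Let $\Pi$ be a rapidly decaying convolution operator that commutes with the lattice symmetries and satisfies $\Pi\mathrm d=0$. Then $\Pi-\sigma(\Pi)\mathrm d^*\mathrm d$ is irrelevant for a unique number $\sigma(\Pi)$.*

*Proof.* Place the bonds at their midpoints. By symmetry, the second order Taylor polynomial of the symbol is $(a_0+a_1|\kappa|^2+a_2\kappa_\mu^2)\delta_{\mu\nu}+a_3\kappa_\mu\kappa_\nu$. The condition $\Pi\mathrm d=0$ gives $a_0=a_2=a_1+a_3=0$. ∎

Fix a smooth function $\chi$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[1,\infty)$. For small $\delta>0$ put
$$\chi_x(U)=\chi\Big(\delta^{-2}\sum_p\omega(p-x)^2F(p)^2\Big),\qquad \mathcal V(r)=\{U:\operatorname{dist}(U_e,1)\le r\,\omega(e)^{-2}\ \ \forall e\}.$$

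**Lemma 2.2.** *Let $f$ be gauge covariant or invariant, located at $0$, with $f(1)=0$. Suppose its $j$-th derivatives are bounded by $a\delta^{-j}$ at rate $8$, at the point $U=1$ for $j=1,2$, and on $\mathcal V(C\delta)$ for $j=3$. Then $\|\chi_0f\|_{j,1}\le Ca\delta^{-j}$ for $0\le j\le3$.*

*Proof.* On the support of $\chi_0$ we have $F(p)\le\delta/\omega(p)$. This gives $\|\chi_0\|_{j,1}\le C\delta^{-j}$ and, by (5), $U^0\in\mathcal V(C\delta)$. Taylor's formula along the bondwise geodesic from $1$ to $U^0$ bounds the $j$-th derivatives of $f$ there by $Ca\delta^{-j}$ at rate $1$. Apply the Leibniz rule. ∎

## 3. Block fields

### 3.1 The blocking

Let $M$ be a large odd multiple of $3$. Cut $\mathbb Z^d$ into cubes $B(y)$ of side $M$ centred at $My$. A bond is *free* if it is not on the comb of a block at its centre. Let $y(e)$ be the block containing the base point of $e$.

Let $\varphi_1$ be the threefold convolution of the uniform law on $M/3$ consecutive integers centred at $0$. Put $\varphi=\varphi_1^{\otimes d}$, which is supported in $B(0)$.

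For a coarse bond $b=(y,y')$ in direction $\mu$, define a random path $\gamma$ as follows. Choose $x\in B(y)$ with offset of law $\varphi$. Choose $x'\in B(y')$ with the same transverse offsets and an independent $\mu$-th offset of law $\varphi_1$. Go from $My$ to $x$, then straight to $x'$, then to $My'$. The first and last parts follow combs at the centres, with independent uniformly random orders of the coordinates.

With $\Gamma_b$ the straight segment from $My$ to $My'$, set
$$Q_b(U)=\exp\Big(\mathbb E_\gamma\,\ell\big(U(\gamma)U(\Gamma_b)^{-1}\big)\Big)\,U(\Gamma_b).$$
This map is smooth and gauge covariant, commutes with lattice symmetries, and involves only bonds within $B(y)\cup B(y')$. Its linearization is $(\hat QA)_b=\mathbb E_\gamma A(\gamma)$.

Start with $U^{(0)}=U$ and $\beta_0=\beta$. Given $\beta_k$, put $\hat\beta_k=M^{d-4}\beta_k$ and
$$U^{(k+1)}_b=Z_b\,Q_b(U^{(k)}).$$
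The $Z_b\in G$ are new independent variables with density proportional to $\exp(-\frac12\hat\beta_k|Z-1|^2)$. They satisfy
$$\mathbb E\exp(\lambda\hat\beta_k|Z_b-1|^2)\le e^{C\lambda},\qquad0\le\lambda\le\tfrac14.\tag{6}$$

Each $U^{(k)}$ has a *score* $s^{(k)}$, meaning that $\mathbb E\nabla_ef=\mathbb E[s^{(k)}_ef]$ for local $C^1$ functions $f$ of $U^{(k)}$. Explicitly,
$$s^{(0)}_e=\beta\nabla_eS,\qquad s^{(k+1)}_b=\hat\beta_k\,\mathbb E[\operatorname{pr}Z_b\mid U^{(k+1)}],\tag{7}$$
where $\operatorname{pr}$ is the orthogonal projection of matrices onto $\mathfrak g$. We write $F_k$ for $F$ evaluated on $U^{(k)}$, and $q_k(t)=\mathbb P(F_k(p)>t)$.

### 3.2 The Gaussian flow

Put $L_0=\mathrm d^*\mathrm d$ and
$$\langle B,L_{k+1}B\rangle=\inf_A\big(M^{4-d}\langle A,L_kA\rangle+\|B-\hat QA\|^2\big).$$
Let $\mathsf P$ be the compression of $L_k+M^{d-4}\hat Q^*\hat Q$ to the free bonds. The minimizer supported on free bonds is $HB$, where $H=M^{d-4}\mathsf P^{-1}\hat Q^*$.

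**Proposition 3.1.** *For large $M$ and all $k$:*

*(a) $L_k$ commutes with the lattice symmetries, $L_k\mathrm d=0$, $L_k\ge c\,\mathrm d^*\mathrm d$, and $|L_k(e,e')|\le Ce^{-c|e-e'|}$.*

*(b) $\mathsf P\ge2c_M$, $1-\hat QH=L_{k+1}$, $\mathrm dH\mathrm d=0$, and for $i=0,1,2$,*
$$|\partial^i\mathrm dH(p,b)|\le CM^{-2-i}e^{-c|p/M-b|},\qquad\sum_{y(e)=y}|H(e,b)|\le CM^{d-1}e^{-c|y-b|}.\tag{8}$$

The proof is in Appendix A. We record two consequences. For $A$ of polynomial growth supported on free bonds,
$$A=H\hat QA+\mathsf P^{-1}L_kA.\tag{9}$$

Next, subtract from $\mathrm dH(\cdot,b)$ its discrete Taylor polynomial of degree $i-1$ at a site $x$, where $i\le2$. That polynomial is a closed 2-form. Passing to axial gauge at $x$, we write $H(\cdot,b)$ as an exact form, plus a polynomial form of degree at most $i$ (absent if $i=0$), plus a remainder $H_{i,x}$. For large $M$, (5) and (8) give
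$$|H_{i,x}(e,b)|\le CM^{-2-i}\,\omega(x/M-b)^9\,\omega(e-x)^{-1/4}.\tag{10}$$

### 3.3 The renormalization step

For $I=(\mu\nu)$, let $a^I$ be a linear 1-form whose curvature is the constant basis 2-form $I$. A gauge invariant function $w$ has $\nabla w(1)=0$. Its Hessian at $1$ is the inner product of $\mathfrak g$ times a bilinear form $w''$ on real 1-forms, which vanishes on exact forms. Put $[w]=\max_{I,I'}|w''(a^I,a^{I'})|$.

**Definition 3.2.** Let $J$ be a force and $w$ a gauge invariant function located at $0$. The pair is *admissible at level $k$* if:

1. $J=\mathbf L_k+N$, with $\|N_e\|_{j,1}\le\delta^{3/2-j}$ for $0\le j\le3$;
2. $N^{\rm lin}$ is irrelevant and is bounded by $K/\beta_k$ at rate $1$;
3. $w(1)=0$, $[w]=1$, and $\|w\|_{j,1}\le K'\delta^{2-j}$ for $0\le j\le3$.

Given such a pair $(J_k,w_k)$ and a number $\lambda_k>0$, define the error
$$\varepsilon_k=\max_e\mathbb E\big|\beta_k^{-1}s^{(k)}_e-J_{k,e}(U^{(k)})\big|+\inf_{a\in\mathbb R}\mathbb E\big|\lambda_k^{-1}\mathbb E[W\mid U^{(k)}]-a-w_k(U^{(k)})\big|.$$

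**Proposition 3.3.** *There is $K'$ such that, for every large $M$, one can choose $\delta,K,\theta_1>0$ with the following property. If $\beta_k$ is large and $(J_k,w_k)$ is admissible, there are $\beta_{k+1}$, $\lambda_{k+1}$ and an admissible pair at level $k+1$ with*
$$|\beta_{k+1}/\hat\beta_k-1|\le K/\beta_k,\qquad\lambda_{k+1}\ge M^{-5}\lambda_k,$$
$$\varepsilon_{k+1}\le C_*\big(\varepsilon_k+q_k(\theta_1)+e^{-c_*\beta_k}\big).\tag{11}$$

At level $0$ take $N_e=\chi_x(\nabla_eS-\mathbf L_{0,e})$, $\lambda_0=[W]$ and $w_0=\chi_0W/\lambda_0$. This pair is admissible by Lemma 2.2, and $\varepsilon_0\le C_*e^{-c_*\beta}$ by (4).

## 4. Integrating out one scale

In this section $U=U^{(k)}$, $V=U^{(k+1)}$, and we drop the index $k$ from $\beta,J,N,w,L$. For fixed $M$, a quantity is $o(1)$ if it becomes arbitrarily small when we take $\delta$ small, then $\beta$ large, then the set $\Lambda$ below large. This is always uniform in $k,J,w$. Rates of functions of the block and fluctuation variables refer to coarse distances.

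### 4.1 The fluctuation field

Put $\bar V_e=1$ for bonds inside a block, and $\bar V_e=V_b$ for bonds joining the two blocks of $b$. For a $\mathfrak g$-valued form $\alpha$ on the free bonds, let
$$\Phi(V,\alpha)_e=e^{\alpha_e}\bar V_e,\qquad\mathcal C(U,V)=\tfrac12M^{d-4}\sum_b|V_b-Q_b(U)|^2 .$$
Choose a smooth equivariant $\zeta:G\to\operatorname{End}\mathfrak g$ such that $\partial_Xf(e^X)=\zeta(e^X)\nabla f(e^X)$ for small $X$. Fix a coarse bond $b_0$ at the origin and put
$$D^0_e(V,\alpha)=\zeta(e^{\alpha_e})(\mathbf L_e+\nabla_e\mathcal C)(\Phi,V),\qquad O^0(V,\alpha)=\operatorname{pr}\big(V_{b_0}Q_{b_0}(\Phi)^{-1}\big).$$
These functions vanish at $(1,0)$, their derivatives decay exponentially, and $\partial_\alpha D^0(1,0)=\mathsf P$.

We modify them away from small fields. The operator $\mathsf S=(\mathsf P-c_M)^{1/2}$ has an exponentially decaying kernel, by the Cauchy formula and conjugation with exponential weights [8]. Multiply $\mathsf S(e,e')$ by the adjoint $V$-transport along the comb path between $y(e)$ and $y(e')$, and call the result $\mathsf S(V)$. Then
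$$\mathsf P(V)=c_M+\mathsf S(V)^*\mathsf S(V)$$
is covariant, is at least $c_M$ for every $V$, and equals $\mathsf P$ at $V=1$. Define
$$\tilde\chi_y=\chi\Big(\delta^{-2}\sum_{p'}\omega(p'-y)^{22}|V_{p'}-1|^2+\delta^{-2}\sum_e\omega(y(e)-y)^{22}|\alpha_e|^2\Big),$$
$$R_e=\tilde\chi_{y(e)}\big(D^0_e(V,\alpha)-D^0_e(V,0)-(\mathsf P(V)\alpha)_e\big),$$
$$Y_e=R_e+\zeta(e^{\alpha_e})N_e(\Phi)-\beta^{-1}(\operatorname{div}\zeta)(e^{\alpha_e}),\qquad D=\mathsf P(V)\alpha+D^0(V,0)+Y.$$
Similarly, let $O=O^0(V,0)+\partial_\alpha O^0(V,0)\alpha+R'$, where $R'$ is $\tilde\chi_0$ times the Taylor remainder of $O^0$.

The functions being cut off vanish to second order at $(1,0)$, so the argument of Lemma 2.2 applies to them. Also, rate $1$ on the fine lattice is rate $\sqrt M\ge11$ on the coarse one. Therefore, for $j\le3$,
$$\|R_e\|_{j,11}+\|R'\|_{j,11}\le C_M\delta^{2-j},\qquad\|Y_e\|_{j,11}\le C_M\delta^{3/2-j}.\tag{12}$$

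Take a large finite set $\Lambda$ of free bonds and set $\alpha=0$ outside it. Consider
$$d\alpha_e=-D_e(V,\alpha)\,dt+\sqrt{2/\beta}\,d\mathcal B_e,\qquad e\in\Lambda,\tag{13}$$
with the same Brownian motions for all $V$.

**Lemma 4.1.** *Equation (13) has a unique stationary solution. The following hold in each fixed $L^r$, $r<\infty$, uniformly in $\Lambda$.*

*(i) $\alpha_e$ is bounded by $C_M$. For $j=1,2,3$, its $j$-th $V$-derivatives are bounded by $C_M(1+\delta^{3/2-j})$ at rate $9$.*

*(ii) For $V\in\mathcal V(\sqrt\delta)$ and fixed $e,b$, we have $\alpha_e=o(1)$, and the total $V_b$-derivative of $\Phi(V,\alpha)_e$ is $H(e,b)+o(1)$.*

*(iii) At $V=1$ we have $\alpha=O(\beta^{-1/2})$ and $\mathbb E\alpha=0$. Let $h^0$ solve $\partial_\alpha D(1,0)h^0+\nabla_bD(1,0)=0$. Then $\nabla_b\alpha-h^0$ is $O(\beta^{-1/2})$ and has expectation $O(\beta^{-1})$, both at rate $9$. The constants depend only on $M,\delta,r$.*

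*Proof.* Conjugation with exponential weights gives
$$|e^{-t\mathsf P(V)}(e,e')|\le C_Me^{-c_Mt-c_M|e-e'|},$$
also after compression to $\Lambda$. By (12), $\partial_\alpha Y$ has norm at most $C_M\sqrt\delta$ on $\ell^\infty$ with any translate of the weight $\omega^{-10}$. For small $\delta$, the Dyson series bounds the propagator of the linearized equation, deterministically, by
$$C_Me^{-c_Mt}\,\omega(y(e)-y(e'))^{10}.\tag{14}$$
The flow is therefore a contraction. Starting it at $t=-\infty$ gives the stationary solution
$$\alpha(0)=\int_{-\infty}^0e^{t\mathsf P(V)}\Big(\sqrt{2/\beta}\,d\mathcal B-(D^0(V,0)+Y)\,dt\Big).\tag{15}$$
This formula bounds $\alpha$.

The $V$-derivatives of $\alpha$ solve the linearized equation with a source. By (12), the source has size $C_M$ for $j=1$, size $C_M\delta^{-1/2}$ for $j=2$, and size $C_M\delta^{-3/2}$ for $j=3$. For each differentiated bond, every term of the source has a factor decaying away from that bond. Hölder's inequality and (14) give (i).

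In (ii), $D^0_e(V,0)$ and $Y_e$ are $o(1)$, so (15) gives $\alpha_e=o(1)$. The coefficients of the equation for $\nabla_b\alpha$ then converge entrywise to those of $\dot h=-\mathsf Ph-\nabla_bD^0(1,0)$. Its stationary solution gives the minimizer $H$. The bound (14) justifies the limit.

At $V=1$ we have $Y(1,0)=0$, and $Y$ has a small Lipschitz constant. So (15) gives $\alpha=O(\beta^{-1/2})$. The law of $\alpha$ is $\operatorname{Ad}$-invariant, so its mean vanishes. The difference $u=\nabla_b\alpha-h^0$ satisfies
$$\dot u=-\partial_\alpha D(1,\alpha)u-g(\alpha),\qquad g(\alpha)=\partial_\alpha D(1,\alpha)h^0+\nabla_bD(1,\alpha).$$
Here $g(0)=0$ and $g$ is $C^2$. Hence $u=O(\beta^{-1/2})$ and $\mathbb Eg=O(\beta^{-1})$. Taking expectations in the equation gives $\partial_\alpha D(1,0)\mathbb Eu=O(\beta^{-1})$, and (14) finishes the proof. ∎

Define $J'_{b_0}(V)$ and $w'(V)$ to be the stationary expectations of $O(V,\alpha)$ and $w(\Phi(V,\alpha))$. Extend $J'$ by translations. Then $J'$ is a bounded force, and $w'$ is gauge invariant.

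### 4.2 Comparison with the true conditional law

**Lemma 4.2.** *For suitable $\theta_1$ and all large $\Lambda$, the $L^1$ norms of $\mathbb E[\operatorname{pr}Z_{b_0}\mid V]-J'_{b_0}(V)$ and of $\mathbb E[w(U)\mid V]-w'(V)$ are bounded by the right side of (11).*

*Proof.* Let $f$ be $O$ or $w\circ\Phi$, and let $\bar f(V)$ be its stationary expectation. Let $\mathcal L$ be the generator of (13). The function $u=\int_0^\infty(e^{t\mathcal L}f-\bar f)\,dt$ solves $\mathcal Lu=\bar f-f$. Apply (12) and (14) to the first two derivatives of the flow in its initial condition. This gives
$$|\partial_{\alpha_e}u|+|\partial^2_{\alpha_e}u|\le C_*\omega(y(e)).$$

Let $\tilde U$ be the gauge transform of $U$, trivial at the block centres, that equals $1$ on the block combs. Put $g_e=\tilde U_e\bar V_e^{-1}$ and $\tilde\alpha_e=1_\Lambda(e)\ell(g_e)$. Both $|g_e-1|$ and $|V_{p'}-1|$ are at most $C_M$ times the maximum of $F$ and $|Z-1|$ over nearby blocks.

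Choose $\theta_1$ small in terms of $M,\delta$, and write $\pi=q_k(\theta_1)+e^{-c_*\beta}$. By a union bound, each of the events $e^{\ell(g_e)}\ne g_e$ and $\tilde\chi_y(V,\tilde\alpha)\ne1$ has probability at most $C_*\pi$.

Varying a free bond $U_e$ changes only $\tilde U_e$. In the joint law of $(U,V)$ its score is $s_e+\beta\nabla_e\mathcal C$. Integrate by parts along $\zeta(g_e)\nabla_{\tilde U_e}$. For any function $|\phi(V)|\le1$, first local and then general by approximation, we obtain
$$\Big|\mathbb E\,\phi(V)\big(\beta^{-1}\Delta_{\alpha_e}u-\langle D^{\rm true}_e,\partial_{\alpha_e}u\rangle\big)(V,\tilde\alpha)\Big|\le C_*\pi\,\omega(y(e)).$$
Here
$$D^{\rm true}_e=\zeta(g_e)\big(\beta^{-1}s_e+\nabla_e\mathcal C\big)-\beta^{-1}(\operatorname{div}\zeta)(g_e),$$
with the bracket transported to the block centre.

If $\beta^{-1}s_e$ is replaced by $J_e$, and $\tilde U$ by $\Phi(V,\tilde\alpha)$, this expression equals $D_e(V,\tilde\alpha)$ wherever $\tilde\chi_{y(e)}=1$. Quasi-locality gives
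$$\mathbb E|D^{\rm true}_e-D_e(V,\tilde\alpha)|\le C_*\Big(\varepsilon_k+\pi+\sum_{e'\text{ free},\,e'\notin\Lambda}\omega(e-e')\Big).$$
Multiply by $\omega(y(e))$ and sum over $e\in\Lambda$. The contribution of the last term tends to zero as $\Lambda$ grows. Thus $|\mathbb E\,\phi(V)(f(V,\tilde\alpha)-\bar f(V))|\le C_*(\varepsilon_k+\pi)$.

For the same reasons, $f(V,\tilde\alpha)$ is within $C_*\pi$ in $L^1$ of $\operatorname{pr}Z_{b_0}$, or of $w(U)$, respectively. Take the supremum over $\phi$. ∎

### 4.3 Contraction

**Lemma 4.3.** *The following bounds hold at rate $8$.*

*(i) On $\mathcal V(\sqrt\delta)$, the $j$-th derivatives of $J'_{b_0}$ are bounded by $(CM^{3-2j}+o(1))\delta^{3/2-j}$ for $j=2,3$.*

*(ii) $J'^{\,\rm lin}-L_{k+1}$ is bounded by $(CK/M+C_{M,\delta})/\beta$ for large $\beta$ and $\Lambda$, with $C_{M,\delta}$ independent of $K$.*

*(iii) $[w']=M^{-4}+o(1)$, and the Hessian of $w'$ at $1$ is bounded by $CM^{-4}(1+K'/M)+o(1)$. On $\mathcal V(\sqrt\delta)$, its third derivatives are bounded by $(CK'M^{-6}+o(1))\delta^{-1}$.*

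*Proof.* (i) Stationarity gives $\mathbb ED=0$, so $\mathbb E\alpha=-\mathsf P_\Lambda(V)^{-1}(D^0(V,0)+\mathbb EY)$. Consequently
$$J'_{b_0}=J^0(V)+\mathbb ER'+\sum_e\mathsf K_e(V)\,\mathbb EY_e,\qquad\mathsf K=-\partial_\alpha O^0(V,0)\,\mathsf P_\Lambda(V)^{-1}.$$
The kernel $\mathsf K$, and the derivatives of $J^0$ and $\mathsf K$, decay exponentially with constants $C_M$. On $\mathcal V(\sqrt\delta)$ we have $\mathsf K_e=M^{4-d}H(e,b_0)+o(1)$.

Differentiate $j$ times. By (12) and Lemma 4.1(i), the result is bounded by $C_M\delta^{3/2-j}$ at rate $9$. It therefore suffices to treat fixed bonds $b_1,\dots,b_j$.

Write $N_e(\Phi)=N_e(\Phi^x)$, with $x$ the base point of $e$. In the chain rule, every term gains a factor $C_M\sqrt\delta$ over $\delta^{3/2-j}$, except the term in which $\nabla^jN_e$ is evaluated on $j$ first derivatives of $\Phi^x$. By Lemma 4.1(ii), those first derivatives are $H_{0,x}(\cdot,b_i)+o(1)$. By (8) and (10), the exceptional term is, up to $o(1)\delta^{3/2-j}$, at most
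$$\delta^{3/2-j}\sum_eM^{4-d}|H(e,b_0)|\;CM^{-2j}\prod_i\omega(e/M-b_i)^9\le CM^{3-2j}\delta^{3/2-j}\min_i\omega(b_i)^9 .$$

(ii) Put $\Pi=N^{\rm lin}$. By Lemma 4.1(iii), up to an error $C_{M,\delta}/\beta$ we may compute $J'^{\,\rm lin}$ from the linearizations of $D$ and $O$ at $(1,0)$. For large $\Lambda$ we may also remove the restriction to $\Lambda$, with the same error. The result is $B\mapsto B-\hat QA$, where
$$(L+\Pi)A+M^{d-4}\hat Q^*(\hat QA-B)=0\quad\text{on free bonds}.$$
Expanding in $\Pi$ gives $L_{k+1}+M^{4-d}H^*\Pi H+O(C_MK^2/\beta^2)$.

Since $\Pi$ is irrelevant, we may replace $H$ by $H_{2,x}$ in $(\Pi H)(e,b)$. So (10) bounds this entry by $CK\beta^{-1}M^{-4}\omega(e/M-b)^9$. The sum against $M^{4-d}H^*$ costs $CM^3$, by (8).

(iii) The third derivatives are estimated as in (i), with no sum over $e$. By Lemma 4.1(iii), the Hessian of $w'$ at $1$ is $w''(H\cdot,H\cdot)+o(1)$. Use (10) with $i=1$ and $x=0$. The polynomial part is a combination of the $a^I$ with coefficients $O(M^{-2})$, so $[w]=1$ gives the stated bound.

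Finally, $La^I=0$ and $\mathrm d\hat Qa^I=M^2\mathrm da^I$. By (9), $Ha^I=M^{-2}a^I$ up to an exact form. This gives the value of $[w']$. ∎

*Proof of Proposition 3.3.* Regard $J'$ as a vector field on configurations, and let $\bar J$ be its average over the signed permutations of coordinates. The score is invariant under this operation. By (7) and Lemma 4.2, $\bar J$ approximates $s^{(k+1)}/\hat\beta_k$ with the error (11). It obeys Lemma 4.3(i) on $\mathcal V(C\delta)$, and Lemma 4.3(ii), with larger constants $C$.

Let $z=\sigma(\bar J^{\rm lin})/\sigma(L_{k+1})$. The denominator is at least $c$ by Proposition 3.1. Both $z-1$ and the irrelevant operator $z^{-1}\bar J^{\rm lin}-L_{k+1}$ are bounded by $C(K/M+C_{M,\delta})/\beta$. Define
$$\beta_{k+1}=z\hat\beta_k,\qquad J_{k+1,b}=\mathbf L_{k+1,b}+\chi_y\big(z^{-1}\bar J_b-\mathbf L_{k+1,b}\big),$$
$$\lambda_{k+1}=[w']\lambda_k,\qquad w_{k+1}=\chi_0\,(w'-w'(1))/[w'],$$
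where $y$ is the base point of $b$. Lemmas 2.2 and 4.3 give
$$\|N_{k+1,b}\|_{j,1}\le(C/M+o(1))\delta^{3/2-j},\qquad\|w_{k+1}\|_{j,1}\le(C+CK'/M+o(1))\delta^{2-j}.$$
Choose $K'$ large, then $M$ large, then $\delta$ small, then $K$ large compared with $C_{M,\delta}$. For large $\beta$ the new pair is admissible. The last cutoffs differ from $1$ with probability at most $C_*(q_k(\theta_1)+e^{-c_*\beta})$. Together with Lemma 4.2 and the tower property, this proves (11). ∎

## 5. Large fields

We will choose two more small constants $\theta$ and $c_0$. Say that level $k$ is *reached* if Proposition 3.3 has been applied $k$ times and $\sum_{j\le k}1/\beta_j\le c_0$. For small $c_0$ this implies
$$\tfrac12M^{(d-4)j}\beta\le\beta_j\le2M^{(d-4)j}\beta,\qquad j\le k.\tag{16}$$
Throughout this section, level $k\ge1$ is reached, and
$$\eta_k=\sum_{j\le k}\big(\varepsilon_j+q_j(\theta)\big).$$

### 5.1 A pointwise estimate

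**Lemma 5.1.** *Let $j\le k$, let $U$ be any configuration, and put $A=A^x(U)$ and $F^Q(p')=|Q(U)_{p'}-1|$. For $|p-x|\le3$ and $i=0,1$,*
$$|\partial^i\mathrm dA(p)|\le CM^{-2-i}\sum_{p'}\omega(p'-x/M)F^Q(p')+C_*\sum_z\omega(z-x)^{1/4}\big(|J_j|+F^2+F/\beta_j\big)(z).$$
*The last bracket is summed over the bonds and plaquettes based at $z$.*

*Proof.* Gauge $A$ to zero on the block combs, with a parameter vanishing at the centres, and apply $\partial^i\mathrm d$ to (9). Since $\mathrm dH\mathrm d=0$, we may put $\hat QA$ in axial gauge at the block of $x$. By (8), the left side is at most
$$CM^{-2-i}\sum_{p'}e^{-c|p'-x/M|}|\mathrm d\hat QA(p')|+C_M\sum_ee^{-c_M|e-x|}|(L_jA)_e|.$$
Now $\mathrm d\hat QA$ and $(L_j+N_j^{\rm lin})A$ are the linear terms of $Q(U^x)_{p'}-1$ and $J_j(U^x)$. The Taylor remainders are quadratic in $U^x-1$, with kernels decaying at rate $1$. Bound these remainders and $N_j^{\rm lin}A$ by (5). ∎

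### 5.2 Transport across a mirror

Let $b$ be the level $k$ bond from $0$ to $\mathbf e_1$. The plane bisecting it lies between sites at every level $j\le k$, and between blocks at every level $j<k$. A non-crossing bond variable therefore depends only on the original variables and the noises on its own side.

For crossing bonds define endomorphisms of $\mathfrak g$ recursively. At level $0$ put $\mathsf X_e=\operatorname{Ad}U_e$. For a crossing bond $b'$ at level $j+1$, split its random path as $\gamma=\gamma_-\,e(\gamma)\,\gamma_+$, where $e(\gamma)$ crosses the plane. Put
$$\mathsf X_{b'}=\operatorname{Ad}(Z_{b'})\;\mathbb E_\gamma\big[\operatorname{Ad}U^{(j)}(\gamma_-)\,\mathsf X_{e(\gamma)}\operatorname{Ad}U^{(j)}(\gamma_+)\big].$$
All these endomorphisms have operator norm at most $1$.

**Lemma 5.2.** *(i) Let $f$ be a bounded local $\mathfrak g$-valued function of $U^{(k)}$ on the positive side, covariant at $\mathbf e_1$. Then $\mathbb E\langle\Theta f,\mathsf X_bf\rangle\ge0$.*

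*(ii) For $\theta$ and $c_0$ small, $\Delta=\|\mathsf X_b-\operatorname{Ad}U^{(k)}_b\|$ satisfies $\mathbb P(\Delta>\frac14)\le C_*(\eta_k+e^{-c_*\beta_k})$.*

*Proof.* Descending from $b$ by successive choices of $e(\gamma)$ gives a random crossing bond at each level $j$. Let $\pi_j$ be its law. Then $\max\pi_j\le2^{-(k-j)}$.

(i) The crossing noises are independent of everything else in the expectation. Integrating them replaces each $\operatorname{Ad}Z$ by a positive scalar. Given $e(\gamma)$, the two halves of $\gamma$ are independent and their laws are mirror images. The expectation is thus a positive multiple of
$$\sum_e\pi_0(e)\,\mathbb E\langle\Theta(T_ef),\operatorname{Ad}(U_e)T_ef\rangle,$$
where $T_e$ is a product of averaged transports on the positive side. The two sides are conditionally independent given $U^{(0)}$. Apply (3) to $\mathbb E[T_ef\mid U^{(0)}]$.

(ii) Put
$$\Omega_j(x)=\sum_e\pi_j(e)(1+|x-e|)^{-d-1},\qquad E_j=\sum_p\Omega_j(p)F_j(p)^2 .$$
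The average $\mathbb E_\gamma\operatorname{Ad}U(\gamma)$ and $\operatorname{Ad}Q_{b'}(U)$ agree to first order in the curvature. Their difference is at most $C_M\sum F^2$, summed over the two blocks. Iterating gives
$$\Delta\le C_M\sum_{j<k}E_j.\tag{17}$$

The weights satisfy $\sum\Omega_j\le C$ and $\max\Omega_j\le C2^{-(k-j)}$. Since $\pi_j$ projects to $\pi_{j+1}$, they also satisfy
$$\sum_x\Omega_j(x)\omega(p'-x/M)\le C\Omega_{j+1}(p'),\qquad\sum_x\Omega_j(x)\omega(z-x)^{1/4}\le C\Omega_j(z).$$
Introduce
$$G_j=\sum_e\Omega_j(e)\,|s^{(j)}_e/\beta_j|^2+\sum_{b'}\Omega_{j+1}(b')\,|Z_{b'}-1|^2,$$
$$B_j=\sum_e\Omega_j(e)\,|s^{(j)}_e/\beta_j-J_{j,e}|+\sum_p\Omega_j(p)\,1\{F_j(p)>\theta\}.$$

Let $1\le j<k$. We have $F(p)\le|\mathrm dA^x(p)|+CF(p)^2$ when $x$ is the base point of $p$. Square Lemma 5.1 with $i=0$ and sum against $\Omega_j$. Use $F^Q\le F_{j+1}+\sum|Z-1|$, use $F^4\le\theta^2F^2+C1\{F>\theta\}$, and note that $J_j$ and $s^{(j)}/\beta_j$ are bounded. This gives
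$$E_j\le CM^{-4}E_{j+1}+C_*(\theta^2+\beta_j^{-2})E_j+C_*(G_j+B_j).$$
For small $\theta$ and $c_0$ we get $E_j\le\frac12E_{j+1}+C_*(G_j+B_j)$. For $j=0$ and $j=k$ we use $E_j\le C(\theta^2+B_j)$. Hence (17) yields
$$\Delta\le C_*\Big(\theta^2+\sum_{1\le j<k}G_j+\sum_{j\le k}B_j\Big),$$
with $C_*$ independent of $\theta$ and $c_0$.

By Markov's inequality, $\sum B_j\le\theta$ outside an event of probability $C\eta_k/\theta$. By (6), (7), conditional Jensen and Cauchy-Schwarz,
$$\mathbb E\exp\big(c_*2^{k-j}\beta_jG_j\big)\le\exp(C_*2^{k-j}).$$
So $G_j\le C_*/\beta_j+\theta\,2^{-(k-j)/2}$ outside an event of probability $\exp(-c_*\theta\beta_j2^{(k-j)/2})$. These probabilities are summable in $j$ by (16). Off all the exceptional events, $\Delta\le C_*(\theta+c_0)$. Fix $\theta$ and $c_0$ so that this is at most $\frac14$. ∎

### 5.3 The tail of the block curvature

**Proposition 5.3.** *There is an exponent $a$, independent of $k$ and $\beta$, such that for all $t>0$,*
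$$q_k(t)\le C_*t^{-a}\big(\eta_k+e^{-c_*\beta_k}\big)+C_*e^{-c_*\beta_kt^2}.$$

*Proof.* We work at level $k$ and put $\eta=\eta_k+e^{-c_*\beta_k}$. Let $p$ be the $(1,2)$-plaquette based at $\mathbf e_1$, and set
$$X_+=\operatorname{Ad}(U_b)\ell(U_p),\qquad X_-=-\Theta\,\ell(U_p).$$
Reflection reverses the orientation of $p$. So, up to terms quadratic in nearby $F$, the quantities $X_\pm$ are the values of $(\mathrm dA^0)_{12}$ at $\pm\mathbf e_1$.

Let $\psi(X)=1\{|X|>t\}X/|X|$. Since $\psi$ is odd, Lemma 5.2(i) gives
$$\mathbb E\langle\psi(X_-),\mathsf X_b\operatorname{Ad}(U_b)^{-1}\psi(X_+)\rangle\le0.$$
The integrand is always at least $-1$. On the event $\mathcal G=\{\Delta\le\frac14,\ |X_+-X_-|\le t/4\}$ it is nonnegative, and it is at least $\frac12$ if in addition $|X_+|>2t$. Therefore
$$q_k(2t)\le3\,\mathbb P(\mathcal G^c)+q_k(\theta).$$

Put $h(x)=\omega(x/M)^{-1/12}$. Suppose that $F(p)\le8t\,h(p)$ and $|J_e|\le c_*t\,h(e)$ for all $p$ and $e$. Each $F^Q(p')$ is at most $CM^2$ times the maximum of $F$ over the adjacent blocks. Lemma 5.1 with $i=1$ then gives
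$$|X_+-X_-|\le Ct/M+C_*(c_*t+t^2+t/\beta_k).$$
This is at most $t/4$ if $M$ and $\beta_k$ are large, $c_*$ is small, and $t\le t_0$ for a small constant $t_0$. Decreasing $\theta$ if necessary, we assume $\theta\le t_0$.

By (6) and (7), $\mathbb P(|J_e|>u)\le2\varepsilon_k/u+Ce^{-c\beta_ku^2}$. A union bound and Lemma 5.2(ii) now give, for $\beta_k^{-1/2}\le t\le\theta$,
$$q_k(2t)\le3\sum_pq_k(8t\,h(p))+C_*\eta/t+C_*e^{-c_*\beta_kt^2}.\tag{18}$$

Let $g(t)=t^{-a}\eta+e^{-c_*\beta_kt^2/4}$. If $a$ and $T$ are large constants, then $3\sum_pg(8t\,h(p))\le\frac12g(2t)$ for all $t\ge T\beta_k^{-1/2}$. Let $\rho$ be the supremum of $q_k(t)/g(t)$ over $t\ge2T\beta_k^{-1/2}$. It is finite because $F$ is bounded. For $t\ge\theta$ the ratio is at most $C_*$, since $q_k(t)\le\eta$. Thus (18) gives $\rho\le\frac12\rho+C_*$. For $t<2T\beta_k^{-1/2}$ the claim is trivial. ∎

## 6. Proofs of the theorems

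### 6.1 Iteration

The blocking gives $q_{k+1}(\theta)\le C_Mq_k(c_M\theta)+C_*e^{-c_*\beta_k}$. Combine this with (11) and Proposition 5.3, or with (4) when $k=0$. As long as level $k$ is reached,
$$\eta_0\le C_*e^{-c_*\beta},\qquad\eta_{k+1}\le C_*(\eta_k+e^{-c_*\beta_k}).$$
Hence $\eta_k\le\sum_{j\le k}C_*^{k-j+1}e^{-c_*\beta_j}$. By (16) and induction, level $k$ is reached and satisfies
$$\eta_k\le C_*e^{-c_*\beta_k}\tag{19}$$
in the following ranges:

- for $d=4$, when $k\le c_1\beta$ with $c_1$ a small constant;
- for $d=3$, when $M^{-k}\beta$ exceeds a large constant.

### 6.2 Correlations of the block field

For $x=R\mathbf e_1$, define the local gauge invariant observable
$$\mathcal O_{R,I,I'}=\beta_k\big\langle\partial_1(\mathrm dA^x)_I(x),\,\partial_1(\mathrm dA^x)_{I'}(x)\big\rangle,\qquad A^x=A^x(U^{(k)}).$$

**Proposition 6.1.** *Let $k\ge1$ be in the above range with $\beta_k$ sufficiently large, and let $v=w_k$ or $v=W$. There are $2\le R\le C_*$ and $I,I'$ such that*
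$$|\operatorname{Cov}(\beta_kv(U^{(k)}),\mathcal O_{R,I,I'})|\ge c_*,$$
*and both variables have variance at most $C_*$.*

*Proof.* By (19) and Proposition 5.3, each moment of $\sqrt{\beta_k}\,F_k(p)$ is bounded. With (5), this bounds the variances.

If the lower bound fails, there is a sequence of states and levels with $\beta_k\to\infty$ along which the covariance tends to zero for every $R\ge2$ and all $I,I'$. Pass to a subsequence on which:

- $\sqrt{\beta_k}A^0(U^{(k)})$ converges in law, with all moments, to a random 1-form $A$;
- $L_k$ converges to an operator $L$ satisfying Proposition 3.1(a);
- $v''$ converges to a form $\mathsf v$ that is nonzero on the span of the $a^I$.

The moments of $\mathrm dA(p)$ are bounded uniformly in $p$. By Taylor's formula, $\beta_kv$ converges jointly to $\frac12\mathsf v(A,A)$.

Let $a$ be a finitely supported $\mathfrak g$-valued 1-form. Transport each $a_e$ from $0$ to the base point of $e$ along the comb, and integrate by parts along $\beta_k^{-1/2}$ times the resulting vector field. Its divergence is $O(\beta_k^{-1/2})$. Also $\sqrt{\beta_k}\,\varepsilon_k\to0$ and $\sqrt{\beta_k}N_k\to0$ in $L^1$. In the limit we obtain
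$$\mathbb E[f\,\langle a,LA\rangle]=\mathbb E[\partial_af].\tag{20}$$
This holds for smooth compactly supported local functions $f$ of $\mathrm dA$. The moment bounds extend it to polynomials $f$ and to rapidly decaying $a$.

Let $X=\langle\psi,\mathrm dA\rangle$ be one colour component of $\partial_1(\mathrm dA)_I(R\mathbf e_1)$. Let $\chi_\tau$ be the Fourier multiplier $\chi(|\kappa|^2/\tau^2)$, with $|\kappa|$ the Euclidean norm. In (20) take
$$a=(1-\chi_\tau)\big(L+\sigma(L)\mathrm d\mathrm d^*\big)^{-1}\mathrm d^*\psi .$$
Then $\langle a,LA\rangle=\langle(1-\chi_\tau)\psi,\mathrm dA\rangle$. This tends to $X$ as $\tau\to0$, because $\psi$ is a difference and so $\|\chi_\tau\psi\|_{\ell^1}=O(\tau)$. Hence $\mathbb E[fX]=\mathbb E[\partial_{u^I_R}f]$, where
$$\mathrm du^I_R=\mathrm d\big(L+\sigma(L)\mathrm d\mathrm d^*\big)^{-1}\mathrm d^*\psi .$$
Applying this identity twice shows that the limiting covariance is $\dim\mathfrak g\cdot\mathsf v(u^I_R,u^{I'}_R)$.

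By Lemma 2.1, the symbol of $L+\sigma(L)\mathrm d\mathrm d^*$ is $\sigma(L)|\kappa|^2+O(|\kappa|^3)$. It is smooth and invertible away from $\kappa=0$. A dyadic decomposition in momentum shows that $\mathrm du^I_R(z)$ equals its continuum counterpart, which is homogeneous of degree $-d-1$ in $z-R\mathbf e_1$, up to $O(|z-R\mathbf e_1|^{-d-2})$.

On the first axis, the continuum kernel of $\mathrm d(-\Delta)^{-1}\mathrm d^*$ is diagonal in $I=(\mu\nu)$. Its entries are a nonzero constant times $(\partial_\mu^2+\partial_\nu^2)\|x\|_2^{2-d}$, and these do not vanish. Therefore
$$R^{d+1}\mathrm du^I_R(z)\to c_I\,\mathrm da^I\qquad(R\to\infty),\qquad c_I\ne0,$$
with the bound $C(1+|z|)^{d+1}$. By dominated convergence,
$$R^{2d+2}\,\mathsf v(u^I_R,u^{I'}_R)\to c_Ic_{I'}\,\mathsf v(a^I,a^{I'}).$$
The right side is nonzero for some $I,I'$. This is a contradiction. ∎

Write $\mathcal O$ for the observable just found, and $\bar{\mathcal O}=\mathbb E[\mathcal O\mid U^{(0)}]$. The latter is local, gauge invariant, and supported in $\{x_1>\frac32M^k\}$.

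*Proof of Theorem A.* Take $k=\lfloor c_1\beta\rfloor$ and $v=w_k$. Since $|\mathcal O|\le C\beta_k$, the definition of $\varepsilon_k$ and (19) give
$$|\operatorname{Cov}(W,\bar{\mathcal O})|=|\operatorname{Cov}(W,\mathcal O)|\ge\lambda_k\big(c_*/\beta_k-C\beta_k\varepsilon_k\big)\ge e^{-C_*\beta}.$$
Reflect in the plane $x_1=t$, where $t=M^k$. The Cauchy-Schwarz inequality of reflection positivity gives
$$\operatorname{Cov}(W,\bar{\mathcal O})^2\le\operatorname{Cov}(W,W_{2t})\operatorname{Var}\bar{\mathcal O}.$$
So $\operatorname{Cov}(W,W_{2t})\ge e^{-C_*\beta}$. By (2), this covariance is at most $Ce^{-2t/\xi}$. Thus $\xi\ge c_*M^k/\beta$, which is exponentially large in $\beta$. ∎

*Proof of Theorem B.* Let $k$ be the largest level for which $M^{-k}\beta$ exceeds a sufficiently large constant. Then $M^k\ge c_*\beta$. Take $v=W$ and put $f=\mathbb E[\beta_kW(U^{(k)})\mid U^{(0)}]$, which is supported in $\{|x_1|<\frac12M^k\}$.

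The two block observables use disjoint sets of noises, so they are conditionally independent given $U^{(0)}$. By Proposition 6.1, $|\operatorname{Cov}(f,\bar{\mathcal O})|\ge c_*$ and both variances are at most $C_*$. The supports are at least $M^k$ apart. Hence $e^{-mM^k}\ge c_*$, that is, $m\le C_*/\beta$. ∎

## Appendix A. Proof of Proposition 3.1

### A.1 Reduction to line averages

Let $(\mathsf QA)(y,\mu)=\sum_x\varphi(x-My)A([x,x+M\mathbf e_\mu])$. Then $\hat QA=\mathsf QA-\mathrm d\lambda$, where $\lambda(y)$ is the average integral of $A$ along the random combs of $B(y)$. Also $\hat Q\mathrm df=\mathrm d(f(M\cdot))$.

Choose $f$ with $f(My)=\lambda(y)$ such that $A+\mathrm df$ vanishes on the block combs. Then $\hat Q(A+\mathrm df)=\mathsf QA$. We may therefore compute $L_{k+1}$ and $\mathrm dH$ with $\mathsf Q$ in place of $\hat Q$.

Composing $k$ steps gives a problem of the form
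$$\inf_A\Big(\mathsf m^{4-d}\langle A,LA\rangle+\langle B-\mathsf QA,\Gamma^{-1}(B-\mathsf QA)\rangle\Big).\tag{21}$$
Here $\mathsf Q$ now averages lines of length $\mathsf m$ with a law $\psi$ supported in a block of side $\mathsf m$. We need two cases.

**Case I** defines $L_k$. Here $\mathsf m=M^k$, $L=\mathrm d^*\mathrm d$, and $\psi$ is the law of $\sum_{j<k}M^jX_j$ with independent $X_j\sim\varphi$. If $\mathsf Q_j$ is the $j$-step average, then $\Gamma=\sum_{j<k}M^{j(d-4)}\mathsf Q_j\mathsf Q_j^*$. Since $\|\mathsf Q_j\|^2\le(CM^{2-d})^j$, we have $1\le\Gamma\le2$ for large $M$. The range of $\Gamma$ is bounded.

**Case II** is one step: $\mathsf m=M$, $L=L_k$, $\psi=\varphi$, $\Gamma=1$. We treat it after Case I has established part (a).

### A.2 Solution in momentum space

Take $B$ to be a plane wave of momentum $\kappa\in[-\pi,\pi]^d$, and write
$$A(x)=\mathsf m^{-1}\sum_la_le^{i\kappa_l\cdot x},\qquad\kappa_l=(\kappa+2\pi l)/\mathsf m,\qquad|l|_\infty<\mathsf m/2 .$$
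Then $\mathsf QA=\sum_lu_la_l$, where $u_l$ is diagonal with entries $\hat\psi(\kappa_l)\,\mathsf m^{-1}\sum_{0\le t<\mathsf m}e^{it\kappa_{l,\mu}}$.

We have $|u_0^{-1}|\le C$. Indeed, each coordinate of $\psi$ is symmetric, has modulus less than $\mathsf m/2$, and has modulus at most $\mathsf m/4$ with probability at least $c$.

Parseval's identity for the top $j$ digits of $\psi$ gives $\sum_{|l|_\infty<M^j/2}|u_l|^2\le C^{j+1}$. Hence, for large $M$,
$$\sum_{l\ne0}|u_l|^2/|l|^2\le C.$$
This also holds for $\kappa$ in a fixed complex neighbourhood of the cube.

For $l\ne0$ put $G_l=\mathsf m^{-2}(L+\mathrm d\mathrm d^*)(\kappa_l)^{-1}$. The symbol $L+\mathrm d\mathrm d^*$ is analytic, vanishes to second order at $0$, and is at least $c|\kappa_l|^2$ at real momenta. So $|G_l|\le C|l|^{-2}$ in a fixed complex neighbourhood. Define
$$\tilde\Gamma=\Gamma+\sum_{l\ne0}u_lG_lu_l^*,\qquad a_0=\big(\mathsf m^2L(\kappa_0)+u_0^*\tilde\Gamma^{-1}u_0\big)^{-1}u_0^*\tilde\Gamma^{-1}B,$$
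$$\mu=\tilde\Gamma^{-1}(B-u_0a_0),\qquad a_l=G_lu_l^*\mu\quad(l\ne0).$$
For real $\kappa$ the inverted matrices are at least $c$. With adjoints continued analytically, $a_0$ and $\mu$ are therefore analytic and bounded in a fixed complex neighbourhood.

These formulas solve the Euler-Lagrange equations
$$\mathsf m^2L(\kappa_l)a_l=u_l^*\mu,\qquad\Gamma\mu=B-\mathsf QA.$$
The second equation and the case $l=0$ hold by construction. Next, $\mathsf m\,u_l\mathrm d(\kappa_l)=\hat\psi(\kappa_l)\mathrm d(\kappa)$. Applying $\mathrm d^*$ to the equation for $l=0$ gives $\mathrm d^*\mu=0$. So every $u_l^*\mu$ is coclosed, and so is $a_l$ for $l\ne0$. The term $\mathrm d\mathrm d^*$ in $G_l$ thus drops out.

The quantities $\mu$ and $\mathrm dA$ do not depend on the choice of minimizer, so they are periodic in $\kappa$. Shifting the contour shows that $B\mapsto\mu$ has an exponentially decaying kernel. This map is $L_k$ in Case I and $L_{k+1}$ in Case II.

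The minimum of (21) equals
$$\mathsf m^2\langle a_0,L(\kappa_0)a_0\rangle+\langle B-u_0a_0,\tilde\Gamma^{-1}(B-u_0a_0)\rangle .$$
By Stokes' formula, $|\mathrm d(\kappa)u_0a_0|\le C\mathsf m|\mathrm d(\kappa_0)a_0|$. So the minimum is at least $c|\mathrm dB|^2$. The symmetries and $L_k\mathrm d=0$ follow from the definition. This proves (a).

### A.3 Bounds on the minimizer

In Case II, $|u_l|\le C\prod_\nu(1+|l_\nu|)^{-3}$. For $i\le2$, the amplitude of $\partial^i\mathrm dA$ is therefore at most
$$CM^{-2-i}\sum_l(1+|l|)^{i-1}\prod_\nu(1+|l_\nu|)^{-3}\le CM^{-2-i}.$$
Shifting the contour gives the first bound in (8). For exact $B$ the minimum is zero, so $\mathrm dH\mathrm d=0$. The identity $1-\hat QH=L_{k+1}$ is the equation $\mu=B-\mathsf QA$.

Finally, let $A$ be supported on free bonds. By Stokes' formula, $|A_e|\le CM\max|\mathrm dA|$ inside a block. On a bond joining the two blocks of $b$, $|A_e-(\hat QA)_b|\le CM^2\max|\mathrm dA|$. The maxima are over the blocks involved. These inequalities give $\mathsf P\ge2c_M$. Applied to $A=H(\cdot,b)$, with $O(M^d)$ interior bonds and $O(M^{d-1})$ joining bonds per block, they give the second bound in (8). ∎
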